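\documentclass[reqno]{amsart}
\usepackage{amssymb,enumerate,xcolor,tikz}
\usetikzlibrary{decorations.markings}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\definecolor{darkred}{rgb}{0.7,0,0}
\newcommand{\defn}[1]{{\color{darkred}\emph{#1}}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\zz}{\mathbf{z}}
\newcommand{\ww}{\mathbf{w}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\mcB}{\mathcal{B}}
\newcommand{\mcP}{\mathcal{P}}
\newcommand{\mcW}{\mathcal{W}}
\newcommand{\Rc}{\check{R}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\ket}[1]{\lvert #1 \rangle}
\newcommand{\bra}[1]{\langle #1 \rvert}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\coinv}{coinv}
\DeclareMathOperator{\ev}{ev}
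\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Puz}{Puz}

\tikzset{strand/.style={thick,blue,postaction={decorate},
  decoration={markings,mark=at position 0.65 with {\arrow{stealth}}}}}
\newcommand{\tri}[4]{\begin{tikzpicture}[scale=1.2,baseline=10pt]
  \draw[gray] (0,0)--(1,0)--(.5,.866)--cycle;
  \coordinate[label=left:$#1$] (l) at (.25,.433);
  \coordinate[label=right:$#2$] (r) at (.75,.433);
  \coordinate[label=below:$#3$] (s) at (.5,0);
  \coordinate (c) at (.5,.289);
  \foreach \p/\q in {#4} {\draw[strand] (\p)--(\q);}
  \end{tikzpicture}}
\newcommand{\rhm}[3]{\begin{tikzpicture}[scale=1.1,baseline=0]
  \draw[gray] (0,.866)--(.5,0)--(0,-.866)--(-.5,0)--cycle;
  \coordinate[label=left:$#1$] (nw) at (-.25,.433);
  \coordinate[label=right:$#2$] (ne) at (.25,.433);
  \coordinate[label=left:$#2$] (sw) at (-.25,-.433);
  \coordinate[label=right:$#1$] (se) at (.25,-.433);
  \coordinate (l) at (-.17,0); \coordinate (r) at (.17,0);
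  \foreach \p/\q in {#3} {\draw[strand] (\p)--(\q);}
  \end{tikzpicture}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Web puzzles for quantum K-theory]{A Littlewood--Richardson rule for the quantum K-theory of cotangent bundles of Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a cancellation-free rule for multiplying the weight functions of the six-vertex model, whose crystal limits are the symmetric and canonical Grothendieck polynomials, modulo the Bethe equations.
This is a Littlewood--Richardson rule for the equivariant quantum K-theory of the cotangent bundle of a Grassmannian.
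The rule is a sum over puzzles that carry an $\mathfrak{sl}_3$ web, and the quantum degree is read off from the corners of the reduced web.
As a consequence, the structure constants are positive.
We also show that they are finite sums of classical structure constants of cotangent bundles of two-step flag varieties.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

Let $\Gr(k,n)$ be the Grassmannian of $k$-planes in $\mathbb{C}^n$.
The Schubert classes in its K-theory are represented by symmetric Grothendieck polynomials~\cite{LS82}, and Buch~\cite{Buch02} found the Littlewood--Richardson rule for their products.
The canonical Grothendieck polynomials of Yeliussizov~\cite{Yel17} differ from these by a fractional linear change of variables, and so they multiply by the same rule.
Both families are characters of crystals, by work of Monical, Pechenik, and Scrimshaw~\cite{MPS21} and of Hawkes and Scrimshaw~\cite{HS20}.

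A crystal is what remains of a module over a quantum group when the deformation parameter $v$ is sent to $0$, and Grothendieck polynomials are themselves a limit of this kind.
They are wave functions of the five-vertex model~\cite{MS13}, which is the six-vertex model at $v=0$.
For generic $v$, they are replaced by the weight functions $W_{\lambda}$, which represent the stable envelopes of the cotangent bundle $T^*\Gr(k,n)$ divided by a class independent of $\lambda$~\cite{AO17,RTV15}.
A second parameter $Q$ enters when the lattice is wrapped around a cylinder.
The variables then satisfy the Bethe equations of the XXZ spin chain, and Pushkar, Smirnov, and Zeitlin~\cite{PSZ20} showed that the resulting algebra is the equivariant quantum K-theory of $T^*\Gr(k,n)$.
Hence the multiplication of the $W_{\lambda}$ is a common generalization of several problems in Schubert calculus:
\begin{itemize}
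\item for $v = 0$ and $Q = 0$, we have the equivariant K-theory of $\Gr(k,n)$, with positive rules in~\cite{PY17,WZJ19} that extend the puzzles of Knutson and Tao~\cite{KT03};
\item for generic $v$ and $Q = 0$, we have the motivic Segre classes, with a positive puzzle rule due to Knutson and Zinn-Justin~\cite{KZJ21};
\item for $v = 0$ and generic (rescaled) $Q$, we have the equivariant quantum K-theory of $\Gr(k,n)$~\cite{BCMP18,BM11,GK17}, with a signed formula in~\cite{GKM26}, a positive Pieri rule in~\cite{FGLX26}, and positive rules for its cohomological limit in~\cite{Buch15,BKPT16}.
\end{itemize}
When both parameters are generic, multiplication by divisors and by tautological classes has been described through quantum groups~\cite{GRTV13,MO19,PSZ20,Su16}.
However, we know of no earlier combinatorial rule or positivity statement for an arbitrary product $W_{\lambda} W_{\mu}$, even in cohomology or without the equivariant parameters.

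In this paper, we give such a rule with all of the parameters present (Theorem~\ref{thm:main}).
As $\Gr(k,n) \cong \Gr(n-k,n)$, we may take $2k \leq n$, and then
\[
W_{\lambda} W_{\mu} \equiv \sum_{\nu} \sum_{P \in \Puz_{\lambda\mu}^{\nu}} \wt(P) \, \langle \omega(P) \rangle \, W_{\nu}
\]
modulo the Bethe equations.
Here $P$ is a puzzle with four edge labels whose boundary is exactly $\lambda, \mu, \nu$, and $\wt(P)$ is a product of local weights.
The pieces of $P$ are decorated with strands that form an $\mathfrak{sl}_3$ web $\omega(P)$.
We compute $\langle \omega(P) \rangle$ by simplifying this web with subtraction-free moves, and a fully simplified web with $d$ counterclockwise arcs at each corner counts as $Q^d$.
Thus a single set of puzzles computes every quantum degree, and the structure constants are positive (Corollary~\ref{cor:positivity}).

Our first step is an analog for cotangent bundles of the ``quantum equals classical'' theorems of~\cite{BKT03,BM11}.
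We show that the coefficient of $Q^d$ is a sum over the torus fixed points of the variety of flags of dimensions $(k-d, n-d)$, rather than the usual $(k-d, k+d)$.
We then write this sum as a partition function of type $D_4^{(1)}$.
The use of $D_4^{(1)}$ for two-step flag varieties, and the argument by exchange relations and a frozen configuration, are due to Knutson and Zinn-Justin~\cite{KZJ17,KZJ21}; we prove the version that we need in our conventions.
The resulting formula has signs.
We remove them by restricting to an $\mathfrak{sl}_3$ inside $D_4$ and applying the web calculus of Kuperberg~\cite{Kup96}.

We use the geometry only to interpret our results, which are stated and proved as identities between rational functions on the solutions of the Bethe equations.
Simplifying a web is not a local operation on the puzzle, and we do not know whether there is a cancellation-free rule with only local weights.

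The remaining sections are arranged as follows.
Section~\ref{sec:background} collects what we need about weight functions, webs, and modules of type $D_4^{(1)}$.
In Section~\ref{sec:puzzles}, we define our puzzles and state the rule.
In Section~\ref{sec:reduction}, we reduce a product modulo the Bethe equations.
In Section~\ref{sec:vertex}, we express the answer by a vertex model.
In Section~\ref{sec:proof}, we pass to webs and finish the proof.

\section{Background}
\label{sec:background}

In this section, we fix our conventions for weight functions, the Bethe algebra, webs, and quantum affine algebras.
Let $v$, $Q$, $\xx = (x_1, \dotsc, x_k)$, and $\zz = (z_1, \dotsc, z_n)$ be indeterminates, and let $\KK = \mathbb{Q}(v, \zz)$.
We write $q := -v$.
For $I \subseteq \{1, \dotsc, n\}$, let $\zz_I = (z_i)_{i \in I}$.
Let $s_i \zz$ be $\zz$ with $z_i$ and $z_{i+1}$ exchanged.
Let $\chi(\cdot)$ be $1$ if its argument is true and $0$ otherwise.

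\subsection{Weight functions and Grothendieck polynomials}

Set
\[
B(\zeta) := \frac{1 - v^2}{1 - v^2 \zeta},
\qquad\qquad
C(\zeta) := \frac{v(\zeta - 1)}{1 - v^2 \zeta}.
\]
We have $B(1) = 1$, $C(1) = 0$, and
\begin{equation}
\label{eq:BC}
B(\zeta) = 1 + v C(\zeta),
\qquad
\zeta B(\zeta) = 1 + v^{-1} C(\zeta),
\qquad
C(v^{-2} \zeta) = C(\zeta^{-1})^{-1}.
\end{equation}

Let $\Lambda$ be the set of words of length $n$ in $\{+, -\}$ with $k$ minus signs.
If the minus signs of $\lambda \in \Lambda$ are in positions $p_1 < \cdots < p_k$, then we identify $\lambda$ with the partition with parts $p_i - i$, whose size we denote by $\abs{\lambda}$.
The \defn{weight function} is
\begin{equation}
\label{eq:W}
W_{\lambda}(\xx; \zz) := \sum_{\sigma \in S_k} \sigma \Biggl( \prod_{i=1}^k \Bigl( B(x_i / z_{p_i}) \prod_{a < p_i} C(x_i / z_a) \Bigr) \prod_{i < j} \frac{1}{C(x_j / x_i)} \Biggr),
\end{equation}
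where $\sigma$ permutes $\xx$.
We say $x_{\sigma(i)}$ \defn{sits at} $p_i$ in the term indexed by $\sigma$.
The poles at $x_i = x_j$ cancel in the sum.

The function $q^{-\abs{\lambda}} W_{\lambda}$ is regular at $v = 0$, where~\eqref{eq:W} becomes the bialternant formula for a factorial Grothendieck polynomial.
If we also put $z_a = 1$ and $x_i = (1 + \beta y_i)/(1 - \alpha y_i)$, then by~\cite[Prop.~3.4]{Yel17} we obtain $(-\alpha-\beta)^{\abs{\lambda}}$ times the canonical Grothendieck polynomial of shape $\lambda$ in $y_1, \dotsc, y_k$.

Let $\Rc_i$ be the linear operator on $\KK\Lambda$ that fixes $\lambda$ if $\lambda_i = \lambda_{i+1}$ and otherwise acts on these two letters by
\begin{equation}
\label{eq:six_vertex}
\ket{+,-} \mapsto \zeta B(\zeta) \ket{+,-} + C(\zeta) \ket{-,+},
\qquad
\ket{-,+} \mapsto B(\zeta) \ket{-,+} + C(\zeta) \ket{+,-},
\end{equation}
where $\zeta = z_{i+1}/z_i$.
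We extend $\lambda \mapsto W_{\lambda}$ linearly.
The next lemma is standard; see, \textit{e.g.},~\cite{RTV15}.

\begin{lemma}
\label{lemma:W}
Let $\lambda, \mu \in \Lambda$.
\begin{enumerate}[\rm (i)]
\item If $\lambda = \lambda' \lambda''$ and $\zz = (\zz', \zz'')$ is split at the same place, then
\[
W_{\lambda}(\xx; \zz) = \sum_{\xx = \xx' \sqcup \xx''} W_{\lambda'}(\xx'; \zz') W_{\lambda''}(\xx''; \zz'') \prod_{y \in \xx''} \frac{\prod_{z \in \zz'} C(y/z)}{\prod_{u \in \xx'} C(y/u)},
\]
where $\xx'$ has one variable for each minus sign of $\lambda'$.
\item Specialize $\xx$ to $(z_a)_{\mu_a = -}$. Then $W_{\lambda}$ vanishes unless $\lambda \subseteq \mu$, and $W_{\mu}$ does not vanish.
\item We have $W_{\lambda}(\xx; \zz) = W_{\Rc_i \lambda}(\xx; s_i \zz)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For~(i), group the terms by the set of variables that sit in $\lambda'$.
For~(ii), in a nonzero term, a variable equal to $z_a$ must sit at a position at most $a$.
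By~(i), it suffices to prove~(iii) for $n = 2$.
When $k = 1$, clearing denominators gives two polynomials of degree at most $1$ in $x_1$, and they agree at $z_1$ and at $z_2$.
When $k = 2$, the product $W_{--} \prod_{i,a} (1 - v^2 x_i/z_a)$ equals $(1-v^2)^2$ times
\[
(1 + v^2) \left( 1 + \frac{v^2 x_1 x_2}{z_1 z_2} \right) - v^2 (x_1 + x_2) \left( \frac{1}{z_1} + \frac{1}{z_2} \right),
\]
which is symmetric in $z_1$ and $z_2$.
\end{proof}

Consequently, the $\KK$-span $\mcW$ of the $W_{\lambda}$ has dimension $\binom{n}{k}$, and every ordering of $\zz$ gives a basis of this same space.

\subsection{The Bethe algebra}

Let $A(y) := \prod_{a=1}^n C(y/z_a)$.
The \defn{Bethe equations} are
\begin{equation}
\label{eq:bethe}
v A(x_i) = Q \prod_{j \neq i} \frac{C(x_i/x_j)}{C(x_j/x_i)}
\qquad (1 \leq i \leq k).
\end{equation}
A solution in the algebraic closure of $\KK(Q)$ is \defn{admissible} if $x_i$, $z_a - v^2 x_i$, $x_i - x_j$, and $x_i - v^2 x_j$ are nonzero for all $a$ and all $i \neq j$.
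For symmetric rational functions $F$ and $G$ with only these factors in their denominators, we write $F \equiv G$ if they agree on every admissible solution.
The \defn{Bethe algebra} $\mcB$ is the $\KK(Q)$-algebra of such functions modulo $\equiv$.
Up to renaming the parameters, this is the presentation of the localized equivariant quantum K-theory of $T^*\Gr(k,n)$ from~\cite{PSZ20}.

By Hensel's lemma, each $k$-subset $I$ gives an admissible solution $\xx = \zz_I + O(Q)$.
Hence the $W_{\lambda}$ are linearly independent in $\mcB$ by Lemma~\ref{lemma:W}(ii).
They form a basis, since up to permutation there are no other admissible solutions~\cite{TV95}, although our proofs do not use this.
We will see in Theorem~\ref{thm:reduction} that there are (necessarily unique) \defn{structure constants} $c_{\lambda\mu}^{\nu,d} \in \KK$ with
\[
W_{\lambda} W_{\mu} \equiv \sum_{\nu \in \Lambda} \sum_{d=0}^k c_{\lambda\mu}^{\nu,d} \, Q^d \, W_{\nu}.
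\]

\subsection{Webs}
\label{sec:webs}

A \defn{web} is a directed graph embedded in a disc, considered up to isotopy, whose vertices are univalent \defn{endpoints} on the boundary or trivalent sources and sinks in the interior.
We allow directed circles with no vertices.
An \defn{arc} is an edge that joins two endpoints.

If the endpoints are placed on a top line and a bottom line, then a web defines a linear map, read from top to bottom.
Each strand carries a three-dimensional space, whose basis vectors are indexed by a \defn{height} $h \in \{0,1,2\}$.
For either choice of directions, the elementary webs act by
\begin{align*}
\text{join:} \ \ \ket{h,h'} & \mapsto \chi(h + h' = 2) \, v^{h-2},
\\
\text{create:} \ \ \phantom{\ket{h,h'}}\llap{$1$} & \mapsto \sum_h v^h \ket{h, 2-h},
\\
\text{merge:} \ \ \ket{h,h'} & \mapsto \chi(h \neq h') \, v^{-\chi(h < h')} \ket{h+h'-1},
\\
\text{split:} \ \ \phantom{\ket{h,h'}}\llap{$\ket{f}$} & \mapsto \sum_{h \neq h', \; h + h' = f+1} v^{\chi(h > h')} \ket{h,h'}.
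\end{align*}

\begin{thm}[{\cite{KK99,Kup96}}]
\label{thm:spider}
The map defined by a web is invariant under isotopy.
Furthermore, a circle equals $v^2 + 1 + v^{-2}$, a face with two sides equals $v + v^{-1}$ times a single strand, and a face with four sides equals the sum of the two ways to connect its four outer edges by two disjoint strands.
\end{thm}

For two strands with opposite directions, let $H$ be the web that splits the left strand and then merges the two rightmost strands.
From the formulas above, we have
\begin{equation}
\label{eq:H}
\begin{aligned}
H \ket{h,h'} & = \ket{h',h} \qquad \text{if } h + h' \neq 2,
\\
H \ket{h,2-h} & = \sum_{f \neq h} v^{h - f + \sgn(f-h)} \ket{2-f,f}.
\end{aligned}
\end{equation}

\subsection{Minuscule modules of type $D_4^{(1)}$}

Let $\epsilon_0, \dotsc, \epsilon_3$ be an orthonormal basis of $\mathbb{R}^4$.
The simple roots of $D_4$ are $\Pi = \{\epsilon_0 - \epsilon_1, \epsilon_1 - \epsilon_2, \epsilon_2 - \epsilon_3, \epsilon_2 + \epsilon_3\}$, and the highest root is $\theta = \epsilon_0 + \epsilon_1$.
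We write $a \succ b$ if $a - b$ is a positive root.
The algebra $U_q'(D_4^{(1)})$ has generators $E_{\alpha}, F_{\alpha}, K_{\alpha}^{\pm 1}$ for $\alpha \in \Pi \cup \{-\theta\}$, and we use the coproduct
\[
E_{\alpha} \mapsto E_{\alpha} \otimes 1 + K_{\alpha} \otimes E_{\alpha},
\qquad
F_{\alpha} \mapsto F_{\alpha} \otimes K_{\alpha}^{-1} + 1 \otimes F_{\alpha},
\qquad
K_{\alpha} \mapsto K_{\alpha} \otimes K_{\alpha}.
\]

We abbreviate the vector $\frac{1}{2}(\pm 1, \pm 1, \pm 1, \pm 1)$ by its four signs.
Let $\Omega_{\sL} = \{\pm \epsilon_i\}$, and let $\Omega_{\sR}$ (resp.~$\Omega_{\sS}$) be the set of such vectors with an even (resp.\ odd) number of minus signs.
For $\sX \in \{\sL, \sR, \sS\}$, the module $V_{\sX}(z)$ has basis $\{\ket{a}\}_{a \in \Omega_{\sX}}$ with
\[
K_{\alpha} \ket{a} = q^{(a,\alpha)} \ket{a},
\quad
E_{\alpha} \ket{a} = z^{-\chi(\alpha = -\theta)} \ket{a + \alpha},
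\quad
F_{\alpha} \ket{a} = z^{\chi(\alpha = -\theta)} \ket{a - \alpha},
\]
where $\ket{b} = 0$ for $b \notin \Omega_{\sX}$.
Define
\[
\sL(z) := V_{\sL}(v^2 z),
\qquad
\sR(z) := V_{\sR}(v^{-2} z),
\qquad
\sS(z) := V_{\sS}(z).
\]

\begin{thm}[{\cite{Chari02,Kas02}}]
\label{thm:irreducible}
A tensor product of these modules with algebraically independent parameters is absolutely irreducible, and it is isomorphic to the tensor product of the same factors in any other order.
\end{thm}

Thus there is a unique isomorphism $\Rc \colon \sX(z) \otimes \sX(w) \to \sX(w) \otimes \sX(z)$ that fixes the tensor square of the highest weight vector.
We only need the following entries (\textit{cf.}~\cite{Jimbo86}).

\begin{lemma}
\label{lemma:R_same}
Let $\zeta = w/z$. The map $\Rc$ fixes every $\ket{a,a}$, and for $a \succ b$, we have
\[
\Rc \ket{a,b} = \zeta B(\zeta) \ket{a,b} + C(\zeta) \ket{b,a},
\qquad
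\Rc \ket{b,a} = B(\zeta) \ket{b,a} + C(\zeta) \ket{a,b}.
\]
\end{lemma}

\begin{proof}
By triality, we can assume $\sX = \sL$.
If $\alpha \in \Pi$ and $(\gamma, \alpha) = -c < 0$, then $E_{\alpha}^c$ sends each $\ket{a,b}$ of weight $\gamma$ to the same nonzero multiple of $\ket{s_{\alpha} a, s_{\alpha} b}$.
Moreover, $s_{\alpha}$ preserves the relation $a \succ b$, since $a - b$ is orthogonal to $\gamma$ and so differs from $\alpha$.
Raising $\gamma$ until it is dominant, we see that $\Rc$ fixes each $\ket{a,a}$ and that
\[
\Rc \ket{a,b} = x \ket{a,b} + y \ket{b,a},
\qquad
\Rc \ket{b,a} = x' \ket{b,a} + y' \ket{a,b}
\]
with the same four scalars for all $a \succ b$.
Applying $F_{-\theta} \Rc = \Rc F_{-\theta}$ to $\ket{-\epsilon_1, \epsilon_2}$ gives $x = \zeta x'$ and $y = y'$.
Finally, $\Rc$ fixes $F_{\epsilon_0 - \epsilon_1} \ket{\epsilon_0, \epsilon_0} = \ket{\epsilon_0, \epsilon_1} + q^{-1} \ket{\epsilon_1, \epsilon_0}$.
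Hence $x = 1 + v^{-1} y$ and $x' = 1 + v y$, which forces $y = C(\zeta)$.
\end{proof}

\section{Web puzzles}
\label{sec:puzzles}

In this section, we state our main result.
We first define puzzles and their weights, and then we explain how to evaluate the web of a puzzle.
We assume $2k \leq n$ throughout this section.

\subsection{Pieces and weights}

Let $T$ be an upward equilateral triangle of side length $n$, with sides called NW, NE, and S.
Cut $T$ into $n$ upward unit triangles along S and $\binom{n}{2}$ vertical rhombi, each made of an upward unit triangle on top of a downward one.
Number the unit edges of S from left to right.
For $i < j$, the \defn{rhombus $(i,j)$} is the one that lies northeast of edge $i$ and northwest of edge $j$.

We label unit edges by elements of the ordered set
\[
\circ < + < - < \bullet.
\]
An edge labeled by a sign is crossed by one strand, and an edge labeled $\circ$ or $\bullet$ is not crossed.
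The strand points into the adjacent upward unit triangle if the sign is $+$ and out of it if the sign is $-$.

\begin{dfn}[Pieces]
A \defn{triangular piece} is an upward or downward unit triangle whose edges of the forms $\diagup$, $\diagdown$, and horizontal have, in this order, one of the ten triples of labels
\begin{gather*}
(+,+,+), \quad (-,-,-), \quad (\circ,\circ,\circ), \quad (\bullet,\bullet,\bullet),
\\
(-,+,\circ), \quad (+,\circ,-), \quad (\circ,-,+), \quad (+,-,\bullet), \quad (-,\bullet,+), \quad (\bullet,+,-).
\end{gather*}
If it has three strands, they meet at a vertex, and if it has two, they are connected.

An \defn{equivariant piece} is a vertical rhombus with both edges $\diagup$ labeled $a$ and both edges $\diagdown$ labeled $b$, where one of the following holds:
\begin{itemize}
\item $a$ and $b$ are equal signs; the two left edges are connected by a strand, as are the two right edges;
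\item $a$ and $b$ are opposite signs; the two left edges are attached to one vertex, the two right edges to another, and these vertices are adjacent;
\item $(a,b)$ is $(+,\bullet)$, $(-,\circ)$, $(\circ,+)$, or $(\bullet,-)$; there is a single strand;
\item $(a,b)$ is $(\circ,\bullet)$ or $(\bullet,\circ)$; there is no strand.
\end{itemize}
\end{dfn}

\begin{figure}
\begin{gather*}
\tri{+}{+}{+}{l/c,r/c,s/c} \;
\tri{-}{-}{-}{c/l,c/r,c/s} \;
\tri{-}{+}{\circ}{r/l} \;
\tri{+}{-}{\bullet}{l/r} \;
\tri{\circ}{\circ}{\circ}{} \;
\tri{\bullet}{\bullet}{\bullet}{}
\\
\rhm{+}{+}{nw/sw,ne/se} \quad
\rhm{-}{-}{sw/nw,se/ne} \quad
\rhm{+}{-}{nw/l,sw/l,r/l,r/ne,r/se} \quad
\rhm{-}{+}{l/nw,l/sw,l/r,ne/r,se/r} \quad
\rhm{\circ}{\bullet}{}
\\
\rhm{+}{\bullet}{nw/se} \quad
\rhm{-}{\circ}{se/nw} \quad
\rhm{\circ}{+}{ne/sw} \quad
\rhm{\bullet}{-}{sw/ne} \quad
\rhm{\bullet}{\circ}{}
\end{gather*}
\caption{The upward triangular pieces, up to rotation, and the ten equivariant pieces. The downward triangular pieces are obtained by a half turn and reversing all strands.}
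\label{fig:pieces}
\end{figure}

The pieces are drawn in Figure~\ref{fig:pieces}.

\begin{dfn}[Puzzles]
\label{defn:puzzle}
For $\lambda, \mu, \nu \in \Lambda$, let $\Puz_{\lambda\mu}^{\nu}$ be the set of tilings of $T$ by pieces, with matching labels, such that NW, NE, and S read from left to right are $\lambda$, $\mu$, and $\nu$, respectively.
We call such a tiling $P$ a \defn{web puzzle}, and we write $\omega(P)$ for the web formed by its strands.
The \defn{weight} $\wt(P)$ is the product of the following factors.
\begin{itemize}
\item The rhombus $(i,j)$ contributes $C(\zeta)$ if it is an equivariant piece, where $\zeta = z_j/z_i$.
Otherwise, let $a$ and $a'$ be the labels of its upper left and lower right edges.
Then it contributes $1$ if $a = a'$, $B(\zeta)$ if $a < a'$, and $\zeta B(\zeta)$ if $a > a'$.
\item Each upward $(\circ,\circ,\circ)$ and each downward $(\bullet,\bullet,\bullet)$ contributes $v$.
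Each downward $(\circ,\circ,\circ)$ and each upward $(\bullet,\bullet,\bullet)$ contributes $v^{-1}$.
\end{itemize}
\end{dfn}

\subsection{Evaluating a web}

We consider webs in $T$ that have $n-k$ entering strands and $k$ exiting strands on each side.
A \defn{side face} is a face that meets the boundary of $T$ in a single segment containing no corner.

\begin{dfn}[Moves]
\label{defn:moves}
A \defn{move} is one of the following operations on a web.
\begin{itemize}
\item[(I)] Remove a circle or an interior face with two or four sides by the corresponding relation in Theorem~\ref{thm:spider}.
\item[(Z)] If a side face has at most one trivalent vertex, then replace the web by $0$.
\item[(H)] If a side face has exactly two trivalent vertices, then delete the edge between them, smooth out both vertices, and reverse the two edges that joined them to the boundary.
\end{itemize}
\end{dfn}

Each move lowers the number of vertices, or preserves it and lowers the number of circles.
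Hence every sequence of moves terminates.

An arc is \defn{clockwise} if it runs from NW to NE, from NE to S, or from S to NW, and it is \defn{counterclockwise} if its reverse is clockwise.
The \defn{honeycomb} of size $h \geq 0$ is the web obtained by tiling a triangle of side length $h$ with triangular pieces $(+,+,+)$.
A web is \defn{standard of degree $d$} if it consists of a honeycomb of size $n - 2k$ and, around each corner of $T$, of $d$ counterclockwise and $k - d$ clockwise arcs in any order.
The next lemma is a case of the classification of reduced webs in a triangle~\cite{DS24,FS22}.

\begin{lemma}
\label{lemma:standard}
A web that admits no move is standard.
\end{lemma}

\begin{proof}
An innermost component that misses the boundary would be a circle or, by Euler's formula, would enclose a face with two or four sides.
So every component meets the boundary, and all faces are discs.
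As long as some face is bounded by one arc and contains exactly one corner, delete this arc.
This creates no new move, since the merged face contains a corner.

Suppose what remains is nonempty.
For a face $f$, let $j$ be its number of angles at trivalent vertices, $b$ its number of boundary segments between consecutive endpoints, and $c$ its number of corners of $T$.
Set $\kappa(f) = 6 - j - 3b - 2c$.
Euler's formula gives $\sum_f \kappa(f) = 0$.
We have $j \geq 6$ if $b = 0$, $j \geq 3$ if $(b,c) = (1,0)$, and $j \geq 1$ if $(b,c) = (1,1)$.
Thus $\kappa(f) \leq 0$ for every face, and so equality always holds.
Therefore $(j,b,c)$ is one of
\[
(6,0,0), \qquad (3,1,0), \qquad (1,1,1), \qquad (0,2,0).
\]
A face of the last type lies between two arcs, and both faces adjacent to an arc must be of this type.
As the web is finite, this type does not occur.
Now glue together one equilateral triangle for each trivalent vertex, following the edges of the web.
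We obtain a flat disc whose boundary is straight except for three angles of $\pi/3$, which is a subdivided equilateral triangle.
Hence the remaining web is a honeycomb or its reverse.

Comparing the total numbers of entering and exiting strands shows that it is the honeycomb of size $n - 2k$ (this includes the empty case).
Let $x_i$ and $y_i$ be the numbers of counterclockwise and clockwise arcs at corner $i \in \mathbb{Z}/3\mathbb{Z}$.
The side between corners $i$ and $i+1$ gives $y_i + x_{i+1} = k = x_i + y_{i+1}$.
Hence $x_1 = x_2 = x_3$ and $y_i = k - x_i$.
\end{proof}

Define the \defn{value} $\langle \omega \rangle \in \mathbb{Z}_{\geq 0}[v^{\pm 1}, Q]$ of a web by applying moves for as long as possible and then replacing each standard web of degree $d$ by $Q^d$.
We show in Proposition~\ref{prop:value} that this does not depend on the choice of moves.

\subsection{The rule}

\begin{thm}
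\label{thm:main}
Let $2k \leq n$. For all $\lambda, \mu \in \Lambda$, we have
\[
W_{\lambda} W_{\mu} \equiv \sum_{\nu \in \Lambda} \sum_{P \in \Puz_{\lambda\mu}^{\nu}} \wt(P) \, \langle \omega(P) \rangle \, W_{\nu}.
\]
\end{thm}

The proof occupies Sections~\ref{sec:reduction}--\ref{sec:proof}.

\begin{ex}
Let $n = 2$, $k = 1$, $\lambda = \mu = {+}{-}$, and $\zeta = z_2/z_1$.
There are three puzzles, which are determined by their rhombus.
If it is an equivariant piece, then $\nu = {+}{-}$, and two moves~(H) give a standard web of degree $0$.
If its lower half is $(-,+,\circ)$, then $\nu = {+}{-}$, and one move~(H) gives degree $1$.
If its lower half is $(\circ,\circ,\circ)$, then $\nu = {-}{+}$, and the web is already standard of degree $1$.
Thus
\[
W_{+-}^2 \equiv \bigl( C(\zeta) + Q \bigr) W_{+-} + v^{-1} \zeta B(\zeta) \, Q \, W_{-+}.
\]
\end{ex}

\begin{ex}
Let $n = 4$ and $k = 2$, and set every $z_a = 1$. We have
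\[
W_{--++} W_{+--+} \equiv W_{+--+} + v W_{+-+-} + Q W_{-+-+} + v Q W_{-++-}.
\]
The last term comes from the puzzle
\[
\begin{tikzpicture}[x={(1.3cm,0cm)},y={(0.65cm,1.126cm)}]
\foreach \i in {0,...,3} {
  \draw[gray] (0,\i)--(4-\i,\i);
  \draw[gray] (\i,0)--(\i,4-\i);
  \draw[gray] (\i+1,0)--(0,\i+1);
}
\coordinate (a) at (.333,.333); \coordinate (b) at (.667,.667);
\coordinate (c) at (.333,1.333); \coordinate (d) at (.333,2.333);
\coordinate (e) at (.667,2.667); \coordinate (f) at (.333,3.333);
\draw[strand] (a)--(0,.5); \draw[strand] (a)--(.5,0); \draw[strand] (a)--(b);
\draw[strand] (1.5,0)--(1,.5)--(b); \draw[strand] (c)--(b);
\draw[strand] (c)--(0,1.5); \draw[strand] (c)--(.5,1.5)--(.5,2)--(d);
\draw[strand] (0,2.5)--(d); \draw[strand] (e)--(d);
\draw[strand] (e)--(1,2.5)--(1.5,2.5); \draw[strand] (e)--(f);
\draw[strand] (0,3.5)--(f); \draw[strand] (.5,3.5)--(f);
\draw[strand] (2.5,0)--(1.5,1)--(1.5,1.5)--(2.5,1.5);
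\draw[strand] (3.5,.5)--(3.5,0);
\node at (1,1.5) {$\circ$};
\foreach \p/\q in {1.5/.5,1.5/2,2.5/.5,3/.5,2.5/1} {\node at (\p,\q) {$\bullet$};}
\foreach \p/\s in {.5/-,1.5/-,2.5/+,3.5/+} {\node[left] at (0,\p) {$\s$};}
\foreach \p/\s in {.5/+,1.5/-,2.5/-,3.5/+} {\node[right] at (\p,4-\p) {$\s$};}
\foreach \p/\s in {.5/-,1.5/+,2.5/+,3.5/-} {\node[below] at (\p,0) {$\s$};}
\end{tikzpicture}
\]
It has weight $v$, and three moves~(H) turn its web into a standard web of degree $1$.
Every other puzzle with this boundary has weight $0$ or is killed by a move~(Z).
\end{ex}

\begin{cor}
\label{cor:positivity}
Let $2k \leq n$. Then
\[
c_{\lambda\mu}^{\nu,d} \in \mathbb{Z}_{\geq 0}\bigl[ v^{\pm 1}, \, C(z_j/z_i) \mid i < j \bigr].
\]
Moreover, when every $z_a = 1$, it is a Laurent polynomial in $v$ with nonnegative coefficients, which is computed by the puzzles with no equivariant piece.
\end{cor}

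\begin{proof}
Combine Theorem~\ref{thm:main} with the first two identities in~\eqref{eq:BC} and with $C(1) = 0$.
\end{proof}

\begin{remark}
Positivity in this basis requires a condition on $k$.
For $k = n = 2$, Theorem~\ref{thm:reduction} gives $W_{--}^2 \equiv (1 - vQ)(1 - v^{-1}Q) W_{--}$.
\end{remark}

\begin{remark}
Put $v = -e^{\varepsilon \hbar/2}$, $z_a = e^{\varepsilon y_a}$, and $x_i = e^{\varepsilon u_i}$, and let $\varepsilon \to 0$.
Then~\eqref{eq:bethe} becomes the presentation of the equivariant quantum cohomology of $T^*\Gr(k,n)$~\cite{GRTV13,MO19}.
The solutions $\xx = \zz_I + O(Q)$ converge coefficientwise, and so the rule holds in this ring with $v = -1$ and $C(z_j/z_i)$ replaced by $(y_j - y_i)/(y_j - y_i + \hbar)$.
If instead we put $Q = v q^n Q_0$ and let $v \to 0$, then we obtain the equations of~\cite{GK17} for $\Gr(k,n)$ itself.
We do not pursue that limit here.
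\end{remark}

\section{Reduction modulo the Bethe equations}
\label{sec:reduction}

In this section, we write a product of two weight functions as a sum over the fixed points of two-step flag varieties.
Here and in Section~\ref{sec:vertex}, any $0 \leq k \leq n$ is allowed.

For $K \subseteq \{1, \dotsc, n\}$, define
\[
Y_K := \prod_{i=1}^k \prod_{a \in K} C(x_i/z_a).
\]
Our first lemma uses a wheel condition in the sense of Feigin and Odesskii.

\begin{lemma}
\label{lemma:span}
The space $\mcW$ is contained in the $\KK$-span of the $Y_K$.
\end{lemma}

\begin{proof}
For $N \subseteq \{1, \dotsc, n\}$, let $U_{k,N}$ be the space of symmetric polynomials in $\xx$, of degree at most $\abs{N}$ in each variable, that vanish when $(x_1, x_2) = (v^{-2} z_a, z_a)$ for some $a \in N$.
For $J \subseteq N$ with $\abs{J} \leq k$, let $r_J$ be evaluation at $(v^{-2} \zz_J, 0, \dotsc, 0)$.

We claim that $f \in U_{k,N}$ is zero if every $r_J(f) = 0$, and we induct on $k$.
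For $a \in N$, the restriction of $f$ to $x_k = v^{-2} z_a$ is $\prod_{i<k} (x_i - z_a)$ times an element of $U_{k-1, N \setminus \{a\}}$, which is zero by induction.
Hence $f$ is a constant multiple of $\prod_{i} \prod_{a \in N} (1 - v^2 x_i/z_a)$, and the constant is $r_{\emptyset}(f) = 0$.

Now take $N = \{1, \dotsc, n\}$, and multiply all of our functions by $\prod_{i,a} (1 - v^2 x_i/z_a)$.
Then each $Y_K$ lies in $U_{k,N}$.
For $\abs{K} \leq k$, it is killed by $r_J$ unless $J \subseteq K$, and it is not killed by $r_K$.
By the claim, these elements form a basis of $U_{k,N}$.

It remains to show that $W_{\lambda}$ lies in $U_{k,N}$.
The degree bound holds since each term of~\eqref{eq:W} is bounded as $x_i \to \infty$.
Set $(x_1, x_2) = (v^{-2} z_a, z_a)$.
A term vanishes if $x_1$ sits to the left of $a$ or if $x_2$ sits to the right of $a$.
Otherwise $x_1$ sits to the right of $x_2$, and the term has the factor $1/C(x_1/x_2) = 0$.
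\end{proof}

From now on, $(I,J)$ denotes a pair of disjoint subsets of $\{1, \dotsc, n\}$ with $\abs{I} + \abs{J} = k$.
We write $d = \abs{J}$, and $M$ is the complement of $I \cup J$.
Define
\[
\Gamma_{IJ} := \prod_{i \in I, \, j \in J} C(z_i/z_j),
\qquad
e_{IJ} := \Gamma_{IJ} \prod_{i \in I, \, m \in M} C(z_i/z_m) \prod_{m \in M, \, j \in J} C(z_m/z_j).
\]
For $F \in \mcW$, let $[F]_{IJ}$ be the coefficient of the word $(-)^{k-d} (+)^{n-k} (-)^d$ when $F$ is expanded in the basis $W_{\lambda}(\xx; \zz_I, \zz_M, \zz_J)$.
We also set
\begin{gather*}
W_{IJ} := W_{(-)^d (+)^{n-k} (-)^{k-d}}(\xx; \zz_J, \zz_M, \zz_I),
\\
Z_{I \cup J} := W_{(-)^k}(\xx; \zz_{I \cup J}),
\qquad\qquad
F_{IJ} := Y_{M \cup J} Z_{I \cup J}.
\end{gather*}
By Lemma~\ref{lemma:W}(iii), none of these depends on the order chosen within the indicated sets.
The Bethe equations enter our proof only through the following lemma.

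\begin{lemma}
\label{lemma:rotation}
We have $F_{IJ} \equiv (Q/v)^d \, W_{IJ}$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lemma:W}(i) to $Z_{I \cup J}$ with $\zz' = \zz_I$ and $\zz'' = \zz_J$. This gives
\[
F_{IJ} = \sum_{\xx = \xx' \sqcup \xx''} W_{(-)^{k-d}}(\xx'; \zz_I) W_{(-)^d}(\xx''; \zz_J) \prod_{\substack{u \in \xx' \\ a \in M \cup J}} C(u/z_a) \prod_{y \in \xx''} \frac{A(y)}{\prod_{u \in \xx'} C(y/u)}.
\]
Multiplying the equations~\eqref{eq:bethe} for all $y \in \xx''$, we can replace the last product by $(Q/v)^d \prod_{y \in \xx'', u \in \xx'} C(u/y)^{-1}$.
The result is $(Q/v)^d$ times the expansion of $W_{IJ}$ given by Lemma~\ref{lemma:W}(i).
\end{proof}

Next, we construct functionals that are dual to the $F_{IJ}$.
Index the variables $\xx$ by $I \cup J$.
For $r \in \{1,2\}$ and a symmetric function $F$ whose only poles are of order at most $r$ along the hyperplanes $x_i = v^{-2} z_a$, let $\rho^r_{IJ}(F)$ be the value of
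\[
F \prod_{j \in J} A(x_j)^{-r}
\qquad \text{at} \qquad
x_i = z_i \ (i \in I), \quad x_j = v^{-2} z_j \ (j \in J).
\]
Note that $\rho^2_{IJ}(FG) = \rho^1_{IJ}(F) \rho^1_{IJ}(G)$.

\begin{lemma}
\label{lemma:rho}
For $F \in \mcW$, we have $\rho^1_{IJ}(F) = v^d \, \Gamma_{IJ} [F]_{IJ}$. Moreover,
\[
\rho^2_{I'J'}(F_{IJ}) = \chi\bigl( (I',J') = (I,J) \bigr) \, v^d \, \Gamma_{IJ}^2 \, e_{IJ}.
\]
\end{lemma}

\begin{proof}
For the first claim, we can assume $I = \{1, \dotsc, k-d\}$, $J = \{n-d+1, \dotsc, n\}$, and $F = W_{\lambda}$.
A term of~\eqref{eq:W} contributes only if each $x_i$ with $i \in I$ sits at a position at most $i$ and each $x_j$ with $j \in J$ sits at a position at least $j$.
Hence $\lambda = (-)^{k-d} (+)^{n-k} (-)^d$ and every $x_a$ sits at $a$.
In this term, the factors that involve only $(x_i)_{i \in I}$ multiply to $1$.
By~\eqref{eq:BC}, each $j \in J$ contributes
\[
v \prod_{i \in I} C(z_i/z_j) \prod_{j' \in J, \, j' > j} C(z_{j'}/z_j) \prod_{j' \in J, \, j' < j} C(z_j/z_{j'})^{-1}.
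\]
The product of these over all $j$ is $v^d \Gamma_{IJ}$.

For the second claim, $\rho^1_{I'J'}(Y_{M \cup J}) = 0$ unless $I' \subseteq I$ and $J' \subseteq M \cup J$, and $\rho^1_{I'J'}(Z_{I \cup J}) = 0$ unless $J' \subseteq I \cup J$.
Together these force $(I',J') = (I,J)$.
In that case, \eqref{eq:BC} and the first claim (for $n = k$) give
\[
\rho^1_{IJ}(Y_{M \cup J}) = \Gamma_{IJ}^2 \prod_{i \in I, \, m \in M} C(z_i/z_m),
\quad
\rho^1_{IJ}(Z_{I \cup J}) = v^d \Gamma_{IJ} \prod_{m \in M, \, j \in J} C(z_m/z_j). \qedhere
\]
\end{proof}

\begin{thm}
\label{thm:reduction}
For all $F, G \in \mcW$, we have
\[
FG \equiv \sum_{(I,J)} Q^{\abs{J}} \, \frac{[F]_{IJ} [G]_{IJ}}{e_{IJ}} \, W_{IJ}.
\]
\end{thm}

\begin{proof}
Fix $K \subseteq \{1, \dotsc, n\}$, and consider the $\binom{n}{k}$ pairs $(I,J)$ with $I \cap K = \emptyset$ and $J \subseteq K$.
For such a pair, $F_{IJ}/Y_K = Y_{M \setminus K} Z_{I \cup J}$ is a weight function for the ordering $(\zz_{M \setminus K}, \zz_{I \cup J}, \zz_{M \cap K})$, and so it lies in $\mcW$.
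These functions are linearly independent by Lemma~\ref{lemma:rho}, and hence they are a basis of $\mcW$.
Therefore $Y_K \mcW$ lies in the span of the $F_{IJ}$.
By Lemma~\ref{lemma:span}, so does $FG$.
We find the coefficients by applying $\rho^2_{IJ}$, which gives the identity of rational functions
\[
FG = \sum_{(I,J)} v^{\abs{J}} \, \frac{[F]_{IJ} [G]_{IJ}}{e_{IJ}} \, F_{IJ}.
\]
The claim follows from Lemma~\ref{lemma:rotation}.
\end{proof}

\section{A vertex model of type $D_4^{(1)}$}
\label{sec:vertex}

Now we identify the coefficient of $Q^d$ in Theorem~\ref{thm:reduction} with a partition function on $T$.
The results up to Proposition~\ref{prop:localization} are a version of the two-step puzzle formula of~\cite{KZJ17,KZJ21}.

\subsection{Rhombi and triangles}

Let $a \in \Omega_{\sL}$ and $b \in \Omega_{\sR}$.
If $(a,b) = \frac{1}{2}$, then $\ket{a,b}$ spans its weight space, and we call it \defn{outer}.
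Otherwise $m = a + b$ lies in $\Omega_{\sS}$.
For each $m \in \Omega_{\sS}$, the elements of $\Omega_{\sL}$ with inner product $\frac{1}{2}$ with $m$ are four orthogonal vectors $a_0 \succ a_1 \succ a_2 \succ a_3$.
We write
\[
[m;r] := \ket{a_r, m - a_r},
\qquad\qquad
[m;r]' := \ket{m - a_r, a_r},
\]
and we call $r$ the \defn{rank}.

\begin{dfn}
\label{defn:R_mixed}
Let $\zeta = z/w$.
Define $\Rc_{\sL\sR} \colon \sL(z) \otimes \sR(w) \to \sR(w) \otimes \sL(z)$ by $\ket{a,b} \mapsto C(\zeta) \ket{b,a}$ on outer vectors and
\[
[m;r] \mapsto [m;r]' + B(\zeta) \sum_{s \neq r} v^{r-s} \zeta^{\chi(r > s)} [m;s]'.
\]
Define $\Delta \colon \sL(z) \otimes \sR(z) \to \sS(z)$ to be zero on outer vectors with $\Delta [m;r] = v^{r-2} \ket{m}$.
Define $\nabla \colon \sS(z) \to \sR(z) \otimes \sL(z)$ by $\nabla \ket{m} = \sum_{s=0}^3 v^{2-s} [m;s]'$.
\end{dfn}

\begin{lemma}
\label{lemma:R_mixed}
The maps $\Rc_{\sL\sR}$, $\Delta$, and $\nabla$ are module homomorphisms, and $\Rc_{\sL\sR} = \nabla \Delta$ when $w = z$.
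\end{lemma}

\begin{proof}
Extend the notation to all $r \in \mathbb{Z}$ by $[m;r+4] = v^4 \zeta [m;r]$, and likewise for $[m;r]'$.
Note that $v^4 \zeta$ is the ratio of the parameters $v^2 z$ and $v^{-2} w$ of the two factors.
For all $r$, we then have
\begin{equation}
\label{eq:periodic}
\Rc_{\sL\sR} [m;r] = [m;r]' + B(\zeta) \sum_{j=1}^3 v^{-j} [m;r+j]'.
\end{equation}
Fix $\alpha \in \Pi \cup \{-\theta\}$.
We check that $\Rc_{\sL\sR}$ commutes with $E_{\alpha}$ and $F_{\alpha}$ on each $\alpha$-string of weights.
A string has at most three elements, and there is nothing to show if it has one.

Suppose it has two.
Then $F_{\alpha}$ moves exactly one factor of each basis vector of the top weight, and $E_{\alpha}$ is its inverse.
The claim is clear if the vectors are outer, so let the top weight be $m \in \Omega_{\sS}$.
If $\alpha \in \Pi$, then $F_{\alpha} [m;r] = [m - \alpha; r]$, since no two of the $a_r$ differ by $\alpha$.
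If $\alpha = -\theta$, then $a_2 = -\epsilon_1$ and $a_3 = -\epsilon_0$, and so $F_{\alpha} [m;r] = v^{-2} w \, [m - \alpha; r+2]$.
The same formulas hold for $[m;r]'$, and the claim follows from~\eqref{eq:periodic}.

Suppose the string is $m + \alpha, m, m - \alpha$.
Its ends are outer; let $x \otimes y$ be the basis vector of weight $m + \alpha$.
There are an integer $r$ and a scalar $g$ such that
\[
x \otimes F_{\alpha} y = g [m;r],
\qquad\qquad
F_{\alpha} x \otimes y = g [m;r+1].
\]
Indeed, $g = 1$ for $\alpha \in \Pi$, while $r = 3$ and $g = v^{-2} w$ for $\alpha = -\theta$.
The other two basis vectors of weight $m$ are killed by $E_{\alpha}$ and $F_{\alpha}$.
From the coproduct, the claim amounts to
\begin{gather*}
\Rc_{\sL\sR} \bigl( [m;r] - v^{-1} [m;r+1] \bigr) = C(\zeta) \bigl( [m;r+1]' - v^{-1} [m;r]' \bigr),
\\
f' \circ \Rc_{\sL\sR} = C(\zeta) f,
\end{gather*}
where $f$ takes the values $-v, 1, 0, 0$ on $[m;r], \dotsc, [m;r+3]$ and $f'$ takes the values $1, -v, 0, 0$ on $[m;r]', \dotsc, [m;r+3]'$.
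Both follow from~\eqref{eq:periodic} and~\eqref{eq:BC}.

When $\zeta = 1$, we have $\Rc_{\sL\sR} = \nabla \Delta$ by definition, so the image of $\nabla$ is a submodule.
The formulas for strings with two elements show that $\nabla$ identifies this submodule with $\sS(z)$.
As $\nabla$ is injective, $\Delta$ is also a homomorphism.
\end{proof}

Define
\[
\mcP_{\zz} \colon \sL(z_1) \otimes \dotsm \otimes \sL(z_n) \otimes \sR(z_1) \otimes \dotsm \otimes \sR(z_n) \to \sS(z_1) \otimes \dotsm \otimes \sS(z_n)
\]
by first moving $\sL(z_j)$ past $\sR(z_i)$ with $\Rc_{\sL\sR}$ for all $i < j$ and then applying $\Delta^{\otimes n}$.
In terms of $T$, the edges $\diagup$, the edges $\diagdown$, and the edges of S carry $\sL$, $\sR$, and $\sS$, respectively.
The rhombus $(i,j)$ acts by $\Rc_{\sL\sR}$ with $\zeta = z_j/z_i$, and each bottom triangle acts by $\Delta$.

In each module, we single out three orthogonal weights, which we call the \defn{letters} $0$, $1$, and $2$:
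\begin{equation}
\label{eq:letters}
\begin{array}{c|ccc|c}
 & 0 & 1 & 2 & \text{order}
\\ \hline
\sL & -\epsilon_1 & \epsilon_3 & -\epsilon_2 & 1 \succ 2 \succ 0
\\
\sR & ({-}{+}{+}{-}) & ({+}{-}{+}{-}) & ({-}{-}{+}{+}) & 1 \succ 0 \succ 2
\\
\sS & ({-}{-}{+}{-}) & ({+}{-}{+}{+}) & ({-}{-}{-}{+}) & 1 \succ 0 \succ 2
\end{array}
\end{equation}
For letters $a$ and $c$, we have $c_{\sL} + c_{\sR} = c_{\sS}$ and
\begin{equation}
\label{eq:products}
(a_{\sL}, c_{\sS}) = \tfrac{1}{2} \Longleftrightarrow a \leq c,
\qquad\qquad
(a_{\sL}, c_{\sR}) = -\tfrac{1}{2} \Longleftrightarrow a \geq c.
\end{equation}
Let $\sigma_d = 0^{k-d} 1^{n-k} 2^d$, and let $V^d_{\sX} \subseteq \sX(z_1) \otimes \dotsm \otimes \sX(z_n)$ be the span of its rearrangements.
This is an entire weight space, since $\Omega_{\sX}$ consists of an orthonormal basis and its negatives.
Hence $\mcP_{\zz}$ maps $V^d_{\sL} \otimes V^d_{\sR}$ to $V^d_{\sS}$.

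\begin{lemma}
\label{lemma:frozen}
For rearrangements $\sigma$ and $\tau$ of $\sigma_d$, we have
\[
\bra{\sigma_d} \mcP_{\zz} \ket{\sigma, \tau} = v^{-d} \, \chi(\sigma = \tau = \sigma_d).
\]
\end{lemma}

\begin{proof}
Consider a nonzero entry $\ket{a,b} \mapsto \ket{b',a'}$ of $\Rc_{\sL\sR}$.
We have $(a,b') = \frac{1}{2}$ unless it is an entry $[m;r] \mapsto [m;r]'$, which equals $1$.

Let $c$ be the first letter of $\sigma_d$, which is the smallest letter that occurs.
By~\eqref{eq:products}, the leftmost bottom triangle forces $\sigma_1 = c$, and so its right edge is $c_{\sR}$.
Now go up the rhombi along NW.
Each has upper left edge $a_{\sL}$ with $a \geq c$ and, by induction, lower left edge $c_{\sR}$.
By~\eqref{eq:products} and the previous paragraph, its opposite edges agree and it contributes $1$.
Thus $\tau_1 = c$, and removing this strip leaves the same problem for $n - 1$.
Finally, the bottom triangles for the letters $0$, $1$, and $2$ have ranks $2$, $2$, and $1$, which gives $v^{-d}$.
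\end{proof}

Let $\Rc_i$ denote the map of Lemma~\ref{lemma:R_same} acting on factors $i$ and $i+1$.

\begin{lemma}
\label{lemma:exchange}
We have $\mcP_{s_i \zz} \circ (\Rc_i \otimes \Rc_i) = \Rc_i \circ \mcP_{\zz}$.
\end{lemma}

\begin{proof}
Give the factors $\sR$ new independent parameters $\ww$.
Let $\mcP_{\zz,\ww}$ be the map to $\sR(w_1) \otimes \sL(z_1) \otimes \dotsm \otimes \sR(w_n) \otimes \sL(z_n)$ that moves $\sL(z_b)$ past $\sR(w_a)$ for all $a \leq b$.
By Lemma~\ref{lemma:R_mixed}, we have $\mcP_{\zz,\zz} = \nabla^{\otimes n} \mcP_{\zz}$.
Let $\Sigma$ exchange the $i$-th and $(i+1)$-th pairs of factors by applying $\Rc_{\sL\sR}$ with $\zeta = z_i/w_{i+1}$, then $\Rc \otimes \Rc$, and then the inverse of $\Rc_{\sL\sR}$ with $\zeta = z_{i+1}/w_i$.
By Theorem~\ref{thm:irreducible}, we have
\[
\mcP_{s_i \zz, s_i \ww} \circ (\Rc_i \otimes \Rc_i) = \Sigma \circ \mcP_{\zz,\ww},
\]
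as both sides multiply the tensor product of the highest weight vectors by the same product of factors $C(z_b/w_a)$.

The map $\Sigma$ is regular at $\ww = \zz$, and $\nabla$ is injective.
Hence $\mcP_{s_i \zz} \circ (\Rc_i \otimes \Rc_i)$ vanishes on the kernel of $\mcP_{\zz}$.
By Lemma~\ref{lemma:frozen} with $k = 0$, we have $\mcP_{\zz} \ket{1^n, 1^n} = \ket{1^n}$, and so $\mcP_{\zz}$ is surjective by Theorem~\ref{thm:irreducible}.
Therefore $\mcP_{s_i \zz} \circ (\Rc_i \otimes \Rc_i) = \phi \circ \mcP_{\zz}$ for a homomorphism $\phi$, which must be a scalar multiple of $\Rc_i$.
Evaluating on $\ket{1^n, 1^n}$ shows that the scalar is $1$.
\end{proof}

\subsection{Quantum equals classical}

Composing the maps $\Rc_i$, we can put the tensor factors in any order, and by Theorem~\ref{thm:irreducible}, the resulting map depends only on that order.
Let $(I,J)$ be as in Section~\ref{sec:reduction} with $\abs{J} = d$.
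For $x \in V^d_{\sX}$, let $\ev_{IJ}(x)$ be the coefficient of $\ket{\sigma_d}$ after putting the factors in the order $(I,M,J)$.
Let $\xi_{IJ} \in V^d_{\sS}$ be the vector that becomes $\ket{2^d 1^{n-k} 0^{k-d}}$ in the order $(J,M,I)$.
By Lemma~\ref{lemma:R_same}, the orders within $I$, $M$, and $J$ do not matter.

\begin{prop}
\label{prop:localization}
For $x \in V^d_{\sL}$ and $y \in V^d_{\sR}$, we have
\[
\mcP_{\zz}(x \otimes y) = v^{-d} \sum_{(I,J), \; \abs{J} = d} \frac{\ev_{IJ}(x) \ev_{IJ}(y)}{e_{IJ}} \, \xi_{IJ}.
\]
\end{prop}

\begin{proof}
Lemmas~\ref{lemma:frozen} and~\ref{lemma:exchange} give $\ev_{IJ} \circ \mcP_{\zz} = v^{-d} \ev_{IJ} \otimes \ev_{IJ}$.
Since the number of pairs $(I,J)$ is $\dim V^d_{\sS}$, it suffices to show that $\ev_{I'J'}(\xi_{IJ})$ is $e_{IJ}$ if $(I',J') = (I,J)$ and $0$ otherwise.

Let $\ell$ be the number of inversions of $2^d 1^{n-k} 0^{k-d}$.
Order each of $J$, $M$, and $I$ as it appears in $(I',M',J')$.
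Then we can pass from $(J,M,I)$ to $(I',M',J')$ by at most $\ell$ adjacent transpositions, and by fewer unless $(I',J') = (I,J)$.
Each $\Rc_i$ removes at most one inversion from a word.
So we can only reach $\sigma_d$ when $(I',J') = (I,J)$ and every step transposes its two letters.
By Lemma~\ref{lemma:R_same}, the coefficient is then $e_{IJ}$.
\end{proof}

A \defn{$d$-lift} of $\lambda \in \Lambda$ is a word obtained by replacing each $+$ by $1$, exactly $d$ of the minus signs by $2$, and the others by $0$.
For such a word $\sigma$, let $\inv(\sigma)$ (resp.~$\coinv(\sigma)$) count the pairs $i < j$ with $(\sigma_i, \sigma_j) = (2,0)$ (resp.~$(0,2)$).
For a linear map $\Psi$ whose relevant matrix entries are defined, set
\begin{equation}
\label{eq:Phi}
\Phi_d(\Psi) := v^d \sum_{\sigma, \tau, \upsilon} q^{\inv(\sigma) - \inv(\tau) + \coinv(\upsilon)} \bra{\upsilon} \Psi \ket{\sigma, \tau},
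\end{equation}
where $\sigma$, $\tau$, and $\upsilon$ run over the $d$-lifts of $\lambda$, $\mu$, and $\nu$, respectively.
By~\eqref{eq:letters}, the coefficients in this sum have the following property in each of the three words:
\begin{itemize}
\item[($*$)] transposing a $1$ with an adjacent letter does not change the coefficient, and if $\{a,b\} = \{0,2\}$ with $a \succ b$, then changing adjacent letters $ab$ to $ba$ multiplies it by $q^{-1}$.
\end{itemize}

\begin{thm}
\label{thm:quantum_classical}
For all $\lambda, \mu, \nu \in \Lambda$ and $0 \leq d \leq k$, we have $c_{\lambda\mu}^{\nu,d} = \Phi_d(\mcP_{\zz})$.
\end{thm}

\begin{proof}
Define $\iota_{\sL} \colon \KK\Lambda \to V^d_{\sL}$, $\iota_{\sR} \colon \KK\Lambda \to V^d_{\sR}$, and $\pi \colon V^d_{\sS} \to \KK\Lambda$ by
\[
\iota_{\sL} \lambda = \sum_{\sigma} q^{\inv(\sigma)} \ket{\sigma},
\qquad
\iota_{\sR} \mu = \sum_{\tau} q^{-\inv(\tau)} \ket{\tau},
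\qquad
\pi \ket{\upsilon} = q^{\coinv(\upsilon)} \nu,
\]
where $\sigma$, $\tau$, and $\upsilon$ denote $d$-lifts of $\lambda$, $\mu$, and $\nu$.
These maps commute with every $\Rc_i$.
Indeed, the letter $1$ is the highest in each row of~\eqref{eq:letters}, so Lemma~\ref{lemma:R_same} reduces to~\eqref{eq:six_vertex} when exactly one of the two letters is $1$.
For the letters $\{a,b\} = \{0,2\}$, we use~($*$) and the fact that $\Rc$ fixes both $\ket{a,b} + q^{-1} \ket{b,a}$ and $\bra{a,b} + q^{-1} \bra{b,a}$ by~\eqref{eq:BC}.

By Lemma~\ref{lemma:W}(iii), it follows that
\[
\ev_{IJ}(\iota_{\sL} \lambda) = [W_{\lambda}]_{IJ},
\qquad
\ev_{IJ}(\iota_{\sR} \mu) = [W_{\mu}]_{IJ},
\qquad
W_{\pi \xi_{IJ}} = W_{IJ}.
\]
By Proposition~\ref{prop:localization}, the weight function of $v^d \pi \mcP_{\zz}(\iota_{\sL} \lambda \otimes \iota_{\sR} \mu)$ is therefore the coefficient of $Q^d$ in Theorem~\ref{thm:reduction}.
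\end{proof}

\begin{remark}
Up to monomial factors and the choice of slopes, the entries $\bra{\upsilon} \mcP_{\zz} \ket{\sigma,\tau}$ are the structure constants of~\cite{KZJ21} for the cotangent bundle of the variety of flags of dimensions $(k-d, n-d)$.
The sum~\eqref{eq:Phi} is not cancellation-free, because $q = -v$.
\end{remark}

\section{From the vertex model to webs}
\label{sec:proof}

In this section, we prove Theorem~\ref{thm:main} by grouping the states of the vertex model into webs.
We assume again that $2k \leq n$.

Assign a label to every weight by the following table.
The three weights with a given sign are listed in order of their heights $0, 1, 2$.
\[
\begin{array}{c|ccc}
 & \sL & \sR & \sS
\\ \hline
\circ & \epsilon_0 & ({-}{-}{-}{-}) & ({+}{-}{-}{-})
\\
+ & \epsilon_1, \epsilon_2, \epsilon_3 & ({+}{+}{-}{-}), ({+}{-}{+}{-}), ({+}{-}{-}{+}) & ({+}{+}{+}{-}), ({+}{+}{-}{+}), ({+}{-}{+}{+})
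\\
- & -\epsilon_3, -\epsilon_2, -\epsilon_1 & ({-}{+}{+}{-}), ({-}{+}{-}{+}), ({-}{-}{+}{+}) & ({-}{+}{-}{-}), ({-}{-}{+}{-}), ({-}{-}{-}{+})
\\
\bullet & -\epsilon_0 & ({+}{+}{+}{+}) & ({-}{+}{+}{+})
\end{array}
\]
This is the decomposition under the $\mathfrak{sl}_3$ with simple roots $\epsilon_1 - \epsilon_2$ and $\epsilon_2 - \epsilon_3$.
The letter $1$ has label $+$, and the letters $0$ and $2$ have label $-$.
The heights of the letters $(0,1,2)$ are
\begin{equation}
\label{eq:heights}
(2,2,1) \text{ in } \sL,
\qquad
(0,1,2) \text{ in } \sR,
\qquad
(1,2,2) \text{ in } \sS.
\end{equation}
We regard a web in $T$ as a linear map as in Section~\ref{sec:webs}, with NW and NE forming the top line and S the bottom line.

\begin{lemma}
\label{lemma:tiles}
The block of $\mcP_{\zz}$ from the labels $(\lambda, \mu)$ to the labels $\nu$ equals
\[
\sum_{P \in \Puz_{\lambda\mu}^{\nu}} \wt(P) \, \omega(P).
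\]
\end{lemma}

\begin{proof}
For each label of $m$, we list the pairs of labels of the vectors $[m;r]$ with their ranks as subscripts, where $h$ is the height of the factor $\sL$:
\[
\begin{array}{c|lll}
+ & (\circ,-)_0 & (+,+)_{1,2} & (-,\bullet)_3
\\
- & (+,\circ)_0 & (-,-)_{1,2} & (\bullet,+)_3
\\
\circ & (\circ,\circ)_0 & (-,+)_{h+1}
\\
\bullet & (+,-)_h & (\bullet,\bullet)_3
\end{array}
\]
These are the ten triples of the triangular pieces.
Comparing Definition~\ref{defn:R_mixed} with Section~\ref{sec:webs}, we find that the block of $\Delta$ (resp.~$\nabla$) with labels $(a,b,c)$ is $u$ (resp.~$u^{-1}$) times the web of the upward (resp.\ downward) piece, where
\[
u = \begin{cases}
v^{-2} & \text{for } (\circ,-,+), \ (+,\circ,-), \ (\circ,\circ,\circ), \\
v & \text{for } (-,\bullet,+), \ (\bullet,+,-), \ (\bullet,\bullet,\bullet), \ (-,+,\circ), \\
1 & \text{otherwise}.
\end{cases}
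\]

We claim that the block of $\Rc_{\sL\sR}$ from labels $(a,b)$ to labels $(b',a')$ is the same block of $\nabla \Delta$ times the factor $1$, $B(\zeta)$, or $\zeta B(\zeta)$ from Definition~\ref{defn:puzzle}, plus $C(\zeta)$ times the web of the equivariant piece with these labels, if there is one.
This is immediate when $a \neq a'$, as the rank increases with the label $a$.
It is also immediate on outer vectors, using~\eqref{eq:H}, and for the entries $[m;r] \mapsto [m;r]'$, to which no equivariant piece contributes.
What remains are the entries $[m;r] \mapsto [m;s]'$ with $r \neq s$, $a = a'$, and $a$ and $b$ both signs.
There $\nabla \Delta$ has entry $v^{r-s}$.
The web of the equivariant piece, which is the identity or $H$, has entry $v^{r - s + \sgn(s-r)}$.
The claim now follows from~\eqref{eq:BC}.

Finally, let $g(\circ) = v^{-2}$, $g(\bullet) = v$, and $g'(\circ) = v$, with all other values of $g$ and $g'$ equal to $1$.
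Then $u / \bigl( g(a) g(b) g'(c) \bigr)$ equals $v$ for $(\circ,\circ,\circ)$, $v^{-1}$ for $(\bullet,\bullet,\bullet)$, and $1$ otherwise.
In the product over a puzzle, the factors $g$ and $g'$ cancel across each interior edge; for this, we give an equivariant piece $g(a)g(b)$ on its upper edges and the inverse on its lower edges.
They are $1$ on the boundary of $T$, and so we are left with $\wt(P)$.
\end{proof}

For a web $\omega$ in $T$, we define $\Phi_d(\omega)$ by~\eqref{eq:Phi}, where $\lambda$, $\mu$, and $\nu$ are the boundary words of $\omega$.

\begin{prop}
\label{prop:value}
For any choice of moves, we have $\langle \omega \rangle = \sum_{d=0}^k \Phi_d(\omega) \, Q^d$.
\end{prop}

\begin{proof}
We first show that the moves preserve $\Phi_d$.
For~(I), this is Theorem~\ref{thm:spider}.
By~\eqref{eq:heights}, the heights of two letters with opposite signs on the same side never sum to $2$.
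Hence $\Phi_d$ kills a web that has a side face with no trivalent vertex.
For the same reason, $H$ transposes two such letters with coefficient $1$ by~\eqref{eq:H}, and so~(H) preserves $\Phi_d$ by~($*$).
A side face with one trivalent vertex is a merge on NW or NE or a split on S.
It kills two equal letters, and by~($*$), the two orders of the letters $0$ and $2$ contribute a multiple of $v^{-1} + q^{-1} = 0$.
Hence~(Z) preserves $\Phi_d$.

By Lemma~\ref{lemma:standard}, it remains to show that $\Phi_d(\omega) = \chi(d = e)$ when $\omega$ is standard of degree $e$.
We can reorder two adjacent arcs of opposite directions at a corner without changing $\Phi_d$.
Indeed, undo a move~(H) at each end and resolve the resulting four-sided face; one term is the reordered web, and the other is killed by~(Z).
So we can assume the arcs are in any fixed order.

Each letter on an entering strand is $1$.
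By~\eqref{eq:heights}, in a nonzero term of~\eqref{eq:Phi}, each clockwise arc must end at a letter $0$ and each counterclockwise arc at a letter $2$.
Thus there is a single term if $d = e$ and none otherwise.
In this term, the $0$'s are to the left of the $2$'s on NW and NE and to their right on S, and so the power of $q$ is trivial.
The arcs at the two bottom corners act as the identity.
At the top corner, each clockwise arc contributes $1$, and each counterclockwise arc contributes $v^{-1}$.

The honeycomb has heights $2$ on NW, $1$ on NE, and $2$ on S.
Removing strips as in Lemma~\ref{lemma:frozen}, we find that each of its merges is $\ket{2,1} \mapsto \ket{2}$ and each of its splits is $\ket{2} \mapsto \ket{1,2}$.
These all have coefficient $1$, and therefore $\Phi_d(\omega) = v^d v^{-d} = 1$ when $d = e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:quantum_classical}, Lemma~\ref{lemma:tiles}, and Proposition~\ref{prop:value}, we have
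\[
\sum_{d=0}^k c_{\lambda\mu}^{\nu,d} \, Q^d
= \sum_{P \in \Puz_{\lambda\mu}^{\nu}} \wt(P) \sum_{d=0}^k \Phi_d\bigl( \omega(P) \bigr) Q^d
= \sum_{P \in \Puz_{\lambda\mu}^{\nu}} \wt(P) \, \langle \omega(P) \rangle. \qedhere
\]
\end{proof}

\begin{thebibliography}{BCMP18}

\bibitem[AO17]{AO17}
M.~Aganagic and A.~Okounkov.
Quasimap counts and Bethe eigenfunctions.
\emph{Mosc. Math. J.}, 17:565--600, 2017.

\bibitem[BCMP18]{BCMP18}
A.~S. Buch, P.-E. Chaput, L.~C. Mihalcea, and N.~Perrin.
A Chevalley formula for the equivariant quantum K-theory of cominuscule varieties.
\emph{Algebr. Geom.}, 5:568--595, 2018.

\bibitem[BKPT16]{BKPT16}
A.~S. Buch, A.~Kresch, K.~Purbhoo, and H.~Tamvakis.
The puzzle conjecture for the cohomology of two-step flag manifolds.
\emph{J. Algebraic Combin.}, 44:973--1007, 2016.

\bibitem[BKT03]{BKT03}
A.~S. Buch, A.~Kresch, and H.~Tamvakis.
Gromov--Witten invariants on Grassmannians.
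\emph{J. Amer. Math. Soc.}, 16:901--915, 2003.

\bibitem[BM11]{BM11}
A.~S. Buch and L.~C. Mihalcea.
Quantum K-theory of Grassmannians.
\emph{Duke Math. J.}, 156:501--538, 2011.

\bibitem[Buc02]{Buch02}
A.~S. Buch.
A Littlewood--Richardson rule for the K-theory of Grassmannians.
\emph{Acta Math.}, 189:37--78, 2002.

\bibitem[Buc15]{Buch15}
A.~S. Buch.
Mutations of puzzles and equivariant cohomology of two-step flag varieties.
\emph{Ann. of Math. (2)}, 182:173--220, 2015.

\bibitem[Cha02]{Chari02}
V.~Chari.
Braid group actions and tensor products.
\emph{Int. Math. Res. Not.}, (7):357--382, 2002.

\bibitem[DS24]{DS24}
D.~C. Douglas and Z.~Sun.
Tropical Fock--Goncharov coordinates for $\mathrm{SL}_3$-webs on surfaces I: construction.
\emph{Forum Math. Sigma}, 12, 2024.

\bibitem[FGLX26]{FGLX26}
N.~J.~Y. Fan, P.~L. Guo, C.~Li, and R.~Xiong.
Schubert calculus in the eye of the storm.
Preprint, arXiv:2611.25956, 2026.

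\bibitem[FS22]{FS22}
C.~Frohman and A.~S. Sikora.
$SU(3)$-skein algebras and webs on surfaces.
\emph{Math. Z.}, 300:33--56, 2022.

\bibitem[GK17]{GK17}
V.~Gorbounov and C.~Korff.
Quantum integrability and generalised quantum Schubert calculus.
\emph{Adv. Math.}, 313:282--356, 2017.

\bibitem[GKM26]{GKM26}
V.~Gorbounov, C.~Korff, and L.~C. Mihalcea.
Quantum K-structure constants and cylindric Grothendieck polynomials for Grassmannians.
Preprint, arXiv:2610.31607, 2026.

\bibitem[GRTV13]{GRTV13}
V.~Gorbounov, R.~Rim\'anyi, V.~Tarasov, and A.~Varchenko.
Quantum cohomology of the cotangent bundle of a flag variety as a Yangian Bethe algebra.
\emph{J. Geom. Phys.}, 74:56--86, 2013.

\bibitem[HS20]{HS20}
G.~Hawkes and T.~Scrimshaw.
Crystal structures for canonical Grothendieck functions.
\emph{Algebr. Comb.}, 3:727--755, 2020.

\bibitem[Jim86]{Jimbo86}
M.~Jimbo.
Quantum $R$ matrix for the generalized Toda system.
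\emph{Comm. Math. Phys.}, 102:537--547, 1986.

\bibitem[Kas02]{Kas02}
M.~Kashiwara.
On level-zero representations of quantized affine algebras.
\emph{Duke Math. J.}, 112:117--175, 2002.

\bibitem[KK99]{KK99}
M.~Khovanov and G.~Kuperberg.
Web bases for $\mathfrak{sl}(3)$ are not dual canonical.
\emph{Pacific J. Math.}, 188:129--153, 1999.

\bibitem[KT03]{KT03}
A.~Knutson and T.~Tao.
Puzzles and (equivariant) cohomology of Grassmannians.
\emph{Duke Math. J.}, 119:221--260, 2003.

\bibitem[Kup96]{Kup96}
G.~Kuperberg.
Spiders for rank $2$ Lie algebras.
\emph{Comm. Math. Phys.}, 180:109--151, 1996.

\bibitem[KZJ17]{KZJ17}
A.~Knutson and P.~Zinn-Justin.
Schubert puzzles and integrability I: invariant trilinear forms.
arXiv:1706.10019, 2017.

\bibitem[KZJ21]{KZJ21}
A.~Knutson and P.~Zinn-Justin.
Schubert puzzles and integrability II: multiplying motivic Segre classes.
arXiv:2102.00563, 2021.

\bibitem[LS82]{LS82}
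A.~Lascoux and M.-P. Sch\"utzenberger.
Structure de Hopf de l'anneau de cohomologie et de l'anneau de Grothendieck d'une vari\'et\'e de drapeaux.
\emph{C. R. Acad. Sci. Paris S\'er. I Math.}, 295:629--633, 1982.

\bibitem[MO19]{MO19}
D.~Maulik and A.~Okounkov.
Quantum groups and quantum cohomology.
\emph{Ast\'erisque}, 408, 2019.

\bibitem[MPS21]{MPS21}
C.~Monical, O.~Pechenik, and T.~Scrimshaw.
Crystal structures for symmetric Grothendieck polynomials.
\emph{Transform. Groups}, 26:1025--1075, 2021.

\bibitem[MS13]{MS13}
K.~Motegi and K.~Sakai.
Vertex models, TASEP and Grothendieck polynomials.
\emph{J. Phys. A}, 46:355201, 2013.

\bibitem[PSZ20]{PSZ20}
P.~P. Pushkar, A.~V. Smirnov, and A.~M. Zeitlin.
Baxter $Q$-operator from quantum K-theory.
\emph{Adv. Math.}, 360:106919, 2020.

\bibitem[PY17]{PY17}
O.~Pechenik and A.~Yong.
Equivariant K-theory of Grassmannians.
\emph{Forum Math. Pi}, 5:e3, 2017.

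\bibitem[RTV15]{RTV15}
R.~Rim\'anyi, V.~Tarasov, and A.~Varchenko.
Trigonometric weight functions as K-theoretic stable envelope maps for the cotangent bundle of a flag variety.
\emph{J. Geom. Phys.}, 94:81--119, 2015.

\bibitem[Su16]{Su16}
C.~Su.
Equivariant quantum cohomology of cotangent bundle of $G/P$.
\emph{Adv. Math.}, 289:362--383, 2016.

\bibitem[TV95]{TV95}
V.~Tarasov and A.~Varchenko.
Completeness of Bethe vectors and difference equations with regular singular points.
\emph{Int. Math. Res. Not.}, (13):637--669, 1995.

\bibitem[WZJ19]{WZJ19}
M.~Wheeler and P.~Zinn-Justin.
Littlewood--Richardson coefficients for Grothendieck polynomials from integrability.
\emph{J. Reine Angew. Math.}, 757:159--195, 2019.

\bibitem[Yel17]{Yel17}
D.~Yeliussizov.
Duality and deformations of stable Grothendieck polynomials.
\emph{J. Algebraic Combin.}, 45:295--344, 2017.

\end{thebibliography}
\end{document}
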